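\documentclass[10pt,a4paper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}\newcommand{\fJ}{\mathfrak J}
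\newcommand{\GL}{\mathrm{GL}}\newcommand{\bU}{\mathbf U}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Frac}{Frac}

\title{On positive proportion non-vanishing for $\mathrm U(n+1)\times\mathrm U(n)$\\ with one form fixed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix an automorphic representation with generic parameter on either factor of a definite Gan--Gross--Prasad pair $\mathrm U(n+1)\times\mathrm U(n)$. Let the form on the other factor vary in level $p^m$, where $p$ is a fixed large split prime and $m\to\infty$. We prove that a positive proportion of the resulting central Rankin--Selberg $L$-values are non-zero. This holds for every $n$, and the fixed form is subject to no ordinarity, slope or Galois image hypothesis.

No moments are computed. We show that an ideal of small codimension in the $p$-adic Hecke algebra yields a relation of small degree in the graded module of completed homology, and that this relation is algebraic over a Frobenius-twisted Hitchin base. The fixed form supplies a space of vectors, transverse to the Hitchin fibres, that is too large to satisfy such a relation.
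\end{abstract}

\setcounter{tocdepth}{1}
{\footnotesize\tableofcontents}

\section{Introduction}

Central $L$-values are expected to be non-zero unless something forces them to vanish. In a given family one may try to produce (a) one non-zero value, (b) as many as a power of the size of the family, or (c) a positive proportion. For Rankin--Selberg $L$-functions of degree $n(n+1)$, the theory of periods has given (a) and (b) in several settings. The usual route to (c) is a mollified second moment. On unitary groups the central value is already the square of a period, so this route asks for a fourth moment of periods.

In this paper we prove (c) for definite unitary groups of every rank in the depth aspect. Either of the two forms may be held fixed; see Theorems \ref{thm:A} and \ref{thm:B} and Corollary \ref{cor:C}. The number of non-zero periods is the dimension of a quotient of a Hecke algebra, and we bound this dimension from below by $p$-adic means.

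\subsection{Set-up and previous work}

Let $E/F$ be a CM extension of a totally real field, and let $\A$ be the adeles of $F$. Let $n\geqslant1$, and let $H\subset G$ be the unitary groups of totally positive definite Hermitian spaces $\mathsf V\subset\mathsf V\oplus E\mathsf e$ of dimensions $n$ and $n+1$, where $\mathsf e$ is a unit vector orthogonal to $\mathsf V$. A pair $(\Pi,\pi)$ of irreducible spaces of automorphic forms on $G$ and $H$ is \emph{distinguished} if
\[
\int_{H(F)\backslash H(\A)}\varphi(h)\overline{\phi(h)}\,dh\neq0\qquad\text{for some }\varphi\in\Pi,\ \phi\in\pi.
\]
We say $\Pi$ has \emph{generic parameter} if it has a weak base change $\Pi_E$ which is a Hermitian Arthur parameter in the sense of \cite{BPCZ}, and likewise for $\pi$. If both have generic parameter and $(\Pi,\pi)$ is distinguished, then $L(\frac12,\Pi_E\times\pi_E^\vee)\neq0$, by the Gan--Gross--Prasad conjecture as proved in \cite{BPCZ}.

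Fix a place $v$ of $F$, split in $E$, with $F_v=\Q_p$. Identify $H(F_v)\subset G(F_v)$ with $\GL_n(\Q_p)\subset\GL_{n+1}(\Q_p)$, and put
\[
K_N(m)=1+p^mM_N(\Z_p),\qquad \beta_N=N(N+1)/2 .
\]
Note that $\beta_N+\beta_{N-1}=N^2$. In rank $N$, the forms of fixed weight and level $UK_N(m)$ make up a space of dimension $\asymp p^{mN^2}$.

For $\GL_2\times\GL_2$ in prime level, (c) is due to Kowalski--Michel--VanderKam \cite{KMV}. Anticyclotomic twists of a fixed form on $\GL_2$ are treated by Cornut--Vatsal \cite{CV}. For general $n$, the existence of a non-vanishing twist of a fixed $\Pi_E$ is shown in \cite{Zha,BPCZ}, and Nelson--Venkatesh \cite{NV} evaluate a first moment with the larger form fixed. With the smaller form fixed, quantitative non-vanishing was proved by Michel--Ramakrishnan--Yang \cite{MRY} for $\mathrm U(2,1)\times\mathrm U(1,1)$. Yang \cite{Yan} treats $\GL_{n+1}\times\GL_n$, obtaining a small power of the size of the family for two fixed forms at once. For definite orthogonal groups, see \cite{SO}. Januszewski \cite{Jan} obtains non-vanishing of character twists in higher rank from $p$-adic $L$-functions, assuming near ordinarity. We know of no earlier result of type (c) for $\mathrm U(n+1)\times\mathrm U(n)$ with $n$ arbitrary and an arbitrary form fixed.

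\subsection{Main results and methods}

We first fix the form on the smaller group.

\begin{thmintro}\label{thm:A}
Suppose $p>4n+4$. Let $\pi$ be an automorphic representation of $H$ with $\pi_v$ generic, and let $V$ be an irreducible representation of $G(F_\infty)$ containing $\pi_\infty$. For every sufficiently small open compact $U\subset G(\A_f^v)$ there is $c>0$ with the following property. For all large $m$, there are at least
\[
c\,p^{m(n+1)(n+2)/2}
\]
pairwise non-isomorphic $\Pi$ of level $UK_{n+1}(m)$, with $\Pi_\infty\cong V$ and $\Pi_v$ supercuspidal, such that $(\Pi,\pi)$ is distinguished. They account for a proportion at least $c$ of the dimension of the space of forms of this weight and level.
\end{thmintro}

The same method applies with the roles reversed.

\begin{thmintro}\label{thm:B}
Suppose $p>16n^2\prod_{d=1}^{n+1}d!$. Let $\Pi$ be an automorphic representation of $G$ with $\Pi_v$ generic. For every sufficiently small open compact $U\subset H(\A_f^v)$ there is $c>0$ with the following property. For all large $m$, there are at least
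\[
c\,p^{mn(n+1)/2}
\]
pairwise non-isomorphic $\pi$ of level $UK_n(m)$, with $\pi_\infty\subset\Pi_\infty$ and $\pi_v$ supercuspidal, such that $(\Pi,\pi)$ is distinguished. They account for a proportion at least $c$ of the dimension of the space of forms of these weights and this level.
\end{thmintro}

A representation with generic parameter is generic at split places. One that is supercuspidal at a split place has generic parameter and cuspidal base change \cite{Lab,Mok,KMSW}. We therefore obtain:

\begin{corintro}\label{cor:C}
Suppose that the fixed representation in Theorem \ref{thm:A} or \ref{thm:B} has generic parameter. Then the theorem applies to it, and each representation counted there has cuspidal base change and satisfies $L(\frac12,\Pi_E\times\pi_E^\vee)\neq0$.
\end{corintro}

The constant $c$ is not explicit, and the method does not give density one. In Theorem \ref{thm:B} the finitely many weights $\pi_\infty\subset\Pi_\infty$ are counted together.

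We outline the proof. The graded Iwasawa algebra of $K_N(1)$ is the ring of functions on $N\times N$ matrices $X$ in characteristic $p$. The characteristic polynomial of the pencil spanned by $X$ and its Frobenius twist defines a map $P$ to affine space of dimension $\beta_N$. Let $N$ be the rank of the varying group and $\beta=\beta_N$.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item The fixed form gives a space $\cW_m$ of $p$-adic forms on $G$, of dimension $\gg p^{m\beta}$. Its graded dual is supported on a fixed cone $Y$ of dimension $\beta$ (\S\ref{sec:completed}, \S\ref{sec:proof}).
\item If $\cW_m$ involves only $\ell$ eigensystems of the varying group, its graded dual is also killed by a polynomial of degree $O(\ell^{1/\beta})$ that is algebraic over the coordinates of $P$. This is Theorem \ref{thm:key}, the main new ingredient.
\item The map $P$ is dominant on the relevant components of $Y$ (\S\ref{sec:pencils}), so the polynomial cuts them properly. Hence $\dim\cW_m\ll\ell^{1/\beta}p^{m(\beta-1)}$, and $\ell\gg p^{m\beta}$.
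\end{enumerate}

Infinitesimal characters were used to bound Iwasawa modules by Dospinescu--Pa\v sk\=unas--Schraen \cite{DPS}. The idea of extracting several relations from the symbol of one Casimir element is due to Sorgdrager \cite{Sor}, who applied it to $\GL_2$ and quaternion groups. Proposition \ref{prop:support} is a version of that idea in families. Lemma \ref{lem:isotropic} adapts Laumon's theorem that the global nilpotent cone is isotropic \cite{Lau}. In characteristic zero, the variety of nilpotent pencils is the nilpotent bicone of Charbonnel--Moreau \cite{CM}.

\section{Nilpotent pencils}\label{sec:pencils}

This section contains the geometry we need. All varieties are over $\overline\F_p$.

\subsection{The twisted nilpotent cone}

A \emph{pencil} is an $N\times N$ matrix $\theta$ of linear forms in $y=(y_0,y_1)$. It is \emph{nilpotent} if all its values are. For $X\in M_N$ let $X^{(p)}$ be the entrywise $p$-th power, and let $\theta_X=y_0X+y_1X^{(p)}$. Writing $c_d$ for the coefficient of degree $d$ of the characteristic polynomial, expand
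\[
c_d(\theta_X)=\sum_{j=0}^dP_{d,j}(X)\,y_0^{d-j}y_1^j .
\]
The $P_{d,j}$ are homogeneous and $P_{d,d}=P_{d,0}^p$. Put
\[
P=(P_{d,j})_{0\leqslant j<d\leqslant N}:M_N\longrightarrow\mathbf A^{\beta_N},\qquad Z_N=P^{-1}(0).
\]
Thus $X\in Z_N$ if and only if $\theta_X$ is nilpotent.

\begin{lemma}\label{lem:isotropic}
Fix three distinct points of $\mathbf P^1$ and nilpotent conjugacy classes $O_1,O_2,O_3$. The variety of nilpotent pencils whose values at these points lie in $O_1,O_2,O_3$ has dimension at most $\frac12\sum\dim O_i$.
\end{lemma}

\begin{proof}
On a nilpotent class, $[Y,X]\mapsto\tr(XY)$ defines a $1$-form $\lambda$, since $XY$ is nilpotent when $Y$ commutes with $X$. Up to sign, $d\lambda$ is the Kirillov form $\tr(X[Y,Y'])$. For $\GL_N$ this is non-degenerate in every characteristic.

Let $\mathbb K$ be the function field of a reduced irreducible component of our variety, and let $\partial$ be a derivation of $\mathbb K$. If $X\in M_N(\mathbb K)$ and $g^{-1}Xg$ is strictly upper triangular, we claim that
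\begin{equation}\label{eq:liouville}
\lambda(\partial X)=\tr(X\,\partial g\,g^{-1}).
\end{equation}
This is clear for an element $\gamma$ conjugating $X$ to its Jordan form, which is constant. In general write $g=\gamma b_1wb_2$ by the Bruhat decomposition. Then
\[
\partial g\,g^{-1}=\partial\gamma\,\gamma^{-1}+\gamma(\partial b_1\,b_1^{-1})\gamma^{-1}+g(b_2^{-1}\partial b_2)g^{-1},
\]
and the last two terms have trace zero against $X$.

Let $\theta$ be the generic pencil. A full flag making $\theta$ strictly triangular at the generic point of $\mathbf P^1_{\mathbb K}$ extends to a flag of subbundles. Extend $\partial$ by $\partial y=0$, and take local frames $g$ adapted to the flag. The expressions $\tr(\theta\,\partial g\,g^{-1})$ do not depend on the frame, so they glue to a linear form in $y$. Represent the three points by vectors with sum zero. By \eqref{eq:liouville}, the sum of the three forms $\lambda$ then vanishes on our component. So the component is generically isotropic in $O_1\times O_2\times O_3$.
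\end{proof}

Call $X\in Z_N$ \emph{mild} if $X$ is regular nilpotent and, when $N\geqslant2$, $\theta_X(y)^{N-2}\neq0$ for all $y\neq0$.

\begin{proposition}\label{prop:Z}
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(i)] $Z_N$ has pure dimension $\beta_{N-1}$. In particular the coordinates of $P$ are algebraically independent.
\item[(ii)] Every component of $Z_N$ containing a regular nilpotent matrix contains a mild point.
\item[(iii)] At most $\prod_{d\leqslant N}d!$ components pass through a regular nilpotent $\xi\in M_N(\F_p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $s\neq0$ and nilpotent classes $O,O'$, let $Z'$ be the set of $X\in Z_N\cap O$ with $X+sX^{(p)}\in O'$. The map $(g,X)\mapsto g\theta_Xg^{-1}$ sends $\GL_N\times Z'$ to the variety of Lemma \ref{lem:isotropic} for $(O,O,O')$. If $g\theta_Xg^{-1}=\theta_{X'}$, then $g^{-1}g^{(p)}$ centralises $X^{(p)}$. As the Lang map is finite, the fibres have dimension at most $N^2-\dim O$. Therefore
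\[
\dim Z'\leqslant\tfrac12\dim O'.
\]
Taking $s=1$ gives $\dim Z_N\leqslant\beta_{N-1}$. Since $Z_N$ is defined by $\beta_N$ equations, (i) follows. If the $(N-2)$-th power vanishes on $O'$, then $\dim O'\leqslant2\beta_{N-1}-4$. The union over all $s$ of the corresponding sets $Z'$ thus has dimension less than $\beta_{N-1}$. This gives (ii).

For (iii) put $X=\xi+\eta$ and $y'=y_0+y_1$, so that $\theta_X=y'(\xi+\eta^{(p)})+y_0(\eta-\eta^{(p)})$. For $j<d$, the coefficient of $y'^jy_0^{d-j}$ in $c_d(\theta_X)$ agrees, up to terms of higher degree in $\eta$, with the same coefficient in $c_d(y'\xi+y_0\eta)$. The latter is a form of degree $d-j$. These $\beta_N$ forms cut out the set of $\eta$ for which $y'\xi+y_0\eta$ is nilpotent. By Lemma \ref{lem:isotropic}, on letting $\xi$ move in its class, this set has dimension at most $3\beta_{N-1}-2\beta_{N-1}$. So the tangent cone of $Z_N$ at $\xi$ lies in a complete intersection of the same dimension and of degree $\prod d!$. This bounds the multiplicity of $Z_N$ at $\xi$.
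\end{proof}

\subsection{Transversality}

Fix $\epsilon\in\{0,1\}$. Consider triples $(\theta,u,u^*)$, where $\theta$ is a nilpotent pencil and $u,u^*$ are a column and a row of forms of degree $\epsilon$ in $y$. A triple is \emph{twisted} if its value at $(0,1)$ is the entrywise $p$-th power of its value at $(1,0)$. Its \emph{moments} are the binary forms $\mu_i=u^*\theta^iu$. Put
\[
\mathrm R_\theta(u,u^*)=\mu_{N-1}(1,0)\cdot\mathrm{Res}(\mu_{N-1},\mu_{N-2}),
\]
omitting the resultant if $N=1$. This is a polynomial of degree at most $4N-4+8\epsilon$ in the coefficients of $u,u^*$, provided $N\geqslant2$ or $\epsilon=1$.

\begin{lemma}\label{lem:moments}
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(i)] If $X$ is mild, then $\mathrm R_{\theta_X}$ is not the zero polynomial.
\item[(ii)] A twisted triple with $\mathrm R_\theta(u,u^*)\neq0$ has the same moments as only finitely many twisted triples.
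\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first factor is non-zero as $X$ is regular. Let $N\geqslant2$. For every $y\in\mathbf P^1$, the condition $\mu_{N-1}(y)=\mu_{N-2}(y)=0$ on $(u,u^*)$ has positive codimension, since $X$ is mild. For all but finitely many $y$ the matrix $\theta_X(y)$ is regular. In a Jordan basis the equations then read $u_1^*u_N=u_1^*u_{N-1}+u_2^*u_N=0$, which has codimension two. So the union over $y$ is not dense.

(ii) On $\mathbf P^1$, the columns $\theta^iu$ and the rows $u^*\theta^i$ define maps
\[
\textstyle\bigoplus_{i<N}\cO(-i-\epsilon)\longrightarrow\cO^N\longrightarrow\bigoplus_{i<N}\cO(i+\epsilon).
\]
The composite is the Hankel matrix $(\mu_{i+j})$. As $\mu_i=0$ for $i\geqslant N$, its determinant is $\pm\mu_{N-1}^N\neq0$. At a zero of $\mu_{N-1}$ it has corank one, because $\mu_{N-2}$ does not vanish there. Its cokernel is thus a torsion sheaf with cyclic stalks, and has finitely many subsheaves. So the moments determine the image of $\cO^N$ up to finitely many choices.

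Two triples with the same moments and the same image differ by some $g\in\mathrm{Aut}(\cO^N)=\GL_N$. If both are twisted, then $g^{-1}g^{(p)}$ commutes with $\theta(0,1)$ and fixes $u(0,1)$. This vector is cyclic, since $\mu_{N-1}(0,1)=\mu_{N-1}(1,0)^p\neq0$. Hence $g\in\GL_N(\F_p)$.
\end{proof}

For $X\in M_{n+1}$ let $X^\flat\in M_n$ be its upper left block. The two theorems correspond to the following data, for which $Y\subset M_{n+1}$ is a cone of pure dimension $\beta$ and $\Phi$ takes values in $\mathbf A^\beta$:
\[
\begin{array}{llll}
\text{Case A:}&Y=\{X:X^\flat\in Z_n\},&\Phi(X)=P(X),&\beta=\beta_{n+1};\\
\text{Case B:}&Y=Z_{n+1},&\Phi(X)=P(X^\flat),&\beta=\beta_n.
\end{array}
\]

\begin{proposition}\label{prop:dominant}
Let $p$ be as in the corresponding theorem. There is $\xi\in Y(\F_p)$ such that $\Phi$ is dominant on every component of $Y$ through $\xi$, and:
\begin{itemize}\setlength{\itemsep}{0pt}
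\item in Case A, $\xi^\flat$ is regular nilpotent and $\xi$ has irreducible characteristic polynomial over $\F_p$;
\item in Case B, $\xi$ is regular nilpotent and $\xi^\flat$ has irreducible characteristic polynomial over $\F_p$.
\end{itemize}
\end{proposition}

\begin{proof}
For dominance, it suffices to find on each such component a point lying in a finite fibre of $\Phi|_Y$.

\emph{Case A.} For $X\in Y$ write $\theta_X=\left(\begin{smallmatrix}\theta&u\\u^*&f\end{smallmatrix}\right)$. Then $(\theta,u,u^*)$ is a twisted triple with $N=n$ and $\epsilon=1$, and
\[
\det(T-\theta_X)=T^n(T-f)-\sum_{i<n}\mu_iT^{n-1-i}.
\]
The same formula for constant matrices shows that a regular nilpotent $\xi^\flat$ can be bordered to have any characteristic polynomial. This gives $\xi$. A component through $\xi$ consists of all borderings of the points of a component of $Z_n$ through $\xi^\flat$. Choose a mild point $X^\flat$ on the latter. Then $\mathrm R_\theta$ is non-zero of degree at most $4n+4<p$. It therefore stays non-zero when the coefficients of $y_1$ are set equal to the $p$-th powers of those of $y_0$. Now apply Lemma \ref{lem:moments}(ii).

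\emph{Case B.} Take $N=n+1$ and $\epsilon=0$. If $u,u^*$ are the last standard column and row, then $\det(T-\theta_X^\flat)=\sum\mu_iT^{n-i}$ for $X\in Y$. Fix a regular nilpotent $\xi$ over $\F_p$, and a mild point $X_l$ on each component through it. Choose $(u,u^*)$ over $\F_p$ at random. When $u$ is cyclic for $\xi$, the polynomial $\sum(u^*\xi^iu)T^{n-i}$ is uniformly distributed. So it is irreducible of degree $n$ with probability at least $(1-1/p)^2/2n\geqslant1/4n$. By Proposition \ref{prop:Z}(iii) and the Schwartz--Zippel lemma, some $\mathrm R_{\theta_{X_l}}$ vanishes with probability at most $4n\prod d!/p<1/4n$. Hence some pair passes both tests. Rescale it so that $u^*u=1$, conjugate by $\GL_N(\F_p)$ to make it standard, and apply Lemma \ref{lem:moments}(ii).
\end{proof}

\section{Completed homology}\label{sec:completed}

We recall the standard structures on $p$-adic automorphic forms, and then locate the support of a Hecke eigenspace. Let $\bU$ be $G$ or $H$, let $N$ be its rank, and let $K=K_N(1)$. Fix $\mathbb C\cong\overline\Q_p$ and a sufficiently large finite extension $L/\Q_p$ containing a primitive $p$-th root of unity $\zeta_p$. Write $\cO,\varpi,\F$ for its integers, a uniformiser and the residue field, and normalise $v_p(p)=1$. The field $L$ never depends on $m$.

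\subsection{Iwasawa algebras}

The group $K$ is uniform, with ordered basis $g_a=\exp(pE_a)$, where $E_a$ runs over the elementary matrices. Put $b_a=g_a-1$. Elements of $\Lambda=\cO[\![K]\!]$ are uniquely series $\sum c_\alpha b^\alpha$. The ring $\Omega=\Lambda/\varpi$ is local, with maximal ideal $\fm$. Its $\fm$-adic order function $\ord$ is a valuation, with graded ring $S=\F[x_a]$ \cite{DDMS}. We view $S$ as the ring of functions on $M_N$.

For rational $0<\rho<1$,
\[
w_\rho\Big(\sum c_\alpha b^\alpha\Big)=\min_\alpha\big(v_p(c_\alpha)+\rho|\alpha|\big)
\]
is a valuation on $\Lambda[1/p]$, with commutative graded ring $\widetilde S=S[\varpi^{\pm1}]$ \cite[\S4]{ST}. Let $\cD_\rho$ be the completion. The image of an element in a graded ring or module is its \emph{symbol}. For $\bU=G$ we order the basis so that the basis for $H$ comes first. Then $w_\rho$ is compatible with $\Lambda_H\subset\Lambda_G$.

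\emph{Small $\rho$} will mean $\rho=\rho_i=1/(p^i(p-1))$ with $i$ large. A fixed element of $\Lambda\smallsetminus\varpi\Lambda$ has, for small $\rho$, the same symbol as its reduction in $\Omega$.

At $\rho_i$ exactly two terms dominate in $E_a=p^{-1}\log(1+b_a)$, and its symbol is $p^{-i-1}(x_a^{p^i}+p^{-1}x_a^{p^{i+1}})$. Let $z_d$ be the Capelli element, a central element of $U(\mathfrak{gl}_N)$ with integer coefficients and leading term $c_d$. Since $w_{\rho_i}(E_a)<0$, the symbol of $z_d$ is
\begin{equation}\label{eq:casimir}
\bar z_d=p^{-d(i+1)}\sum_{j=0}^dp^{-j}P_{d,j}^{p^i}.
\end{equation}
Here $p$ stands for its own symbol, which is a power of $\varpi$ times a constant.

\begin{lemma}\label{lem:poly}
Let $\rho\leqslant1/p$ and $k>N^2$. If the symbol of $\lambda\in\cD_\rho$ contains a monomial of degree at most $k$ in $x$, then the distribution $\lambda$ is non-zero on some polynomial of degree at most $5k$ in the matrix entries.
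\end{lemma}

\begin{proof}
Write $\prod g_a^{s_a}=1+pY$. Then $Y$ is a power series in $s$ with linear term $s$, whose coefficients in degree $j$ have valuation at least $(j-1)/2$. The inverse series has the same property. Hence for $|\alpha|\leqslant k$, the function $\binom s\alpha$ differs from a polynomial in $Y$ of degree at most $5k$ by an element of $p^k\Z_p\langle s\rangle$.

The $\alpha'$-th Mahler coefficient of $f\in\Z_p\langle s\rangle$ is divisible by $\alpha'!$, so $v_p(\lambda(f))\geqslant w_\rho(\lambda)-N^2$. If $\lambda=\sum c_\alpha b^\alpha$ kills the polynomials of degree at most $5k$, it follows that $v_p(c_\alpha)\geqslant w_\rho(\lambda)+k-N^2>w_\rho(\lambda)$ for all $|\alpha|\leqslant k$. No such $\alpha$ can then occur in the symbol.
\end{proof}

\subsection{Automorphic forms and Hecke algebras}

Let $V$ be the weight in Theorem \ref{thm:A}, or $\Pi_\infty$ in Theorem \ref{thm:B}. View it as an algebraic representation over $L$, and factor it as $V_v\otimes V^v$ according to $v$ and the other places above $p$. Let $\cA_\bU$ be the space of smooth $\bU(F)$-equivariant functions $\bU(\A_f)\to V^*$. Over $\mathbb C$ this is the space of $\bU(F_\infty)$-maps from $V$ to automorphic forms.

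For $U\subset\bU(\A_f^v)$ open compact, let $\cC$ be the space of continuous functions $\phi:\bU(F)\backslash\bU(\A_f)\to(V^v)^*$ with $\phi(gu)=u_p^{-1}\phi(g)$ for $u\in U$. There is a $\bU(F_v)$-equivariant map
\[
\cA_\bU^U\otimes V_v\longrightarrow\cC,\qquad f\otimes x\longmapsto\big(g\mapsto\langle g_p^{-1}f(g),x\rangle\big),
\]
which is injective for $\bU=G$ (see \cite[\S3.2]{Eme}). Choose a $U$-stable lattice in $(V^v)^*$ with a basis, and representatives $\gamma_j$ for $\bU(F)\backslash\bU(\A_f)/UK$, one of which is $1$. As $K$ is torsion-free, $\phi\mapsto(g\mapsto\phi(\gamma_jg^{-1}))_j$ identifies $\cC$ with $C(K,L)^h$. The dual of the unit ball is then $\cM=\Lambda^h$, whose \emph{basis vectors} are coordinates of evaluation at the $\gamma_j$. We extend $\ord$ to $\overline\cM=\cM/\varpi$, and $w_\rho$ to $\cM[1/p]$, coordinatewise.

Let $\T\subset\mathrm{End}_\Lambda(\cM)$ be the closed $\cO$-algebra generated by the spherical Hecke operators at the split places outside a finite set. Let $\cC_{\leqslant k}\subset\cC$ consist of the tuples of polynomials of degree at most $k$ in the matrix entries. The union of these spaces is dense. Each $\cC_{\leqslant k}$ is a sum of $O(k^N)$ isotypic components for algebraic representations of $K$, each of multiplicity $O(k^{\beta_{N-1}})$. The multiplicity spaces consist of classical forms, on which $\T$ acts semisimply. Hence
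\begin{equation}\label{eq:count}
\text{the $L$-algebra generated by $\T$ and the $z_d$ on $\cC_{\leqslant k}$ has dimension $O(k^{\beta_N})$.}
\end{equation}
Galois representations enter only through the following known result.

\begin{theorem}\label{thm:sen}
After enlarging $L$, the algebra $\T$ is a finite product of quotients of power series rings $\cO[\![t]\!]$ in finitely many variables. For each factor and each central $z\in U(\mathfrak{gl}_N)$, there is a series $\Delta_z\in L[\![t]\!]$, convergent on the open unit polydisc, which acts as $z$ on the corresponding summand of the dual of every $\cC_{\leqslant k}$.
\end{theorem}

\begin{proof}
Classical eigensystems have Galois representations whose Hodge--Tate weights above $v$ give the infinitesimal character, up to a fixed normalisation \cite{Lab,EGH,KMSW}. They interpolate to a determinant over $\T$. So $\T$ is a quotient of a finite product of pseudodeformation rings, which are Noetherian \cite{Che}. By \cite[Thm.~1.1]{PQ}, the symmetric functions of the Hodge--Tate--Sen weights of a family of determinants over a rigid space are rigid functions. These lift to the polydisc, which is quasi-Stein.
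\end{proof}

The variables $t$ act topologically nilpotently on $\cM$, so $\Delta_z$ converges as a matrix over each $\cD_\rho$. By Lemma \ref{lem:poly}, for $\rho\leqslant1/p$ this matrix is the scalar $z$.

\subsection{The support of the special fibre}

Let $\fJ$ be the Jacobson radical of $\T$.

\begin{proposition}\label{prop:support}
There is $q\geqslant1$ such that, for all $d,j$ and every basis vector $e$, the element $P_{d,j}^qe$ is the symbol of an element of $\fJ\overline\cM$. In particular
\[
\dim\overline\cM/(\fJ\overline\cM+\fm^k\overline\cM)=O(k^{\beta_{N-1}}).
\]
\end{proposition}

\begin{proof}
The claim is that the $P_{d,j}^q$ kill $\gr(\overline\cM/\fJ\overline\cM)$; the estimate then follows from Proposition \ref{prop:Z}(i). Summands of $\cM$ are free, so we may assume that $\T$ is a quotient of $\cO[\![t]\!]$. Let $\cJ$ be the kernel of $\Lambda[\![t]\!]^h\to\cM$.

Expand elements of $\Lambda[\![t]\!]^h$ in the monomials $\varpi^lt^\gamma b^\alpha e$, with Teichm\"uller coefficients. We use two orders on monomials. The first is lexicographic in $(l,|\gamma|,|\alpha|,\gamma,\alpha,e)$. The second is by the weight $l\,v_p(\varpi)+\tau|\gamma|+\rho|\alpha|$, with ties broken by the first. For both, least terms multiply as they would in a commutative ring.

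By Dickson's lemma, the least monomials of $\cJ$ for the first order are the multiples of those of finitely many $r_1,\dots,r_s\in\cJ$. As $\cM$ is $\varpi$-torsion-free, we may take the $r_l$ indivisible by $\varpi$. Let $\bar r_l\in S[t]^h$ be the part of $r_l\bmod\varpi$ on which $(|\gamma|,|\alpha|)$ is least. Fix $\tau>0$ small, and then let $\rho$ be small. Then $\bar r_l$ is the weighted symbol of $r_l$, and $r_l$ has the same least monomial for both orders.

Divide any $r\in\cJ$ by the $r_l$, using the second order. This converges, as there are finitely many monomials of bounded weight. The remainder lies in $\cJ$ and contains no multiple of the least monomial of any $r_l$. By the choice of the $r_l$, it is zero. So the weighted symbol of every element of $\cJ[1/p]$ lies in $\sum\widetilde S[t]\bar r_l$.

Let $\Delta'$ be a truncation of $\Delta=\Delta_{z_d}$. The difference between the image of $\Delta'(t)e$ in $\cM[1/p]=\Lambda[1/p]^h$ and $\Delta'(t)e$ itself lies in $\cJ[1/p]$. These differences converge to $z_de-\Delta(t)e$ for the weight. The weight of $\Delta(t)$ depends only on $\tau$, whereas $w_\rho(z_d)\to-\infty$ as $\rho\to0$. So for small $\rho=\rho_i$ we get $\bar z_de\in\sum\widetilde S[t]\bar r_l$. Comparing coefficients of powers of $\varpi$ in \eqref{eq:casimir} gives $P_{d,j}^{p^i}e\in\sum S[t]\bar r_l$. Now set $t=0$. Each $\bar r_l|_{t=0}$ is either zero or the symbol of the reduction of $r_l|_{t=0}\in\fJ\cM$.
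\end{proof}

\section{Symbols of Hecke ideals}\label{sec:symbols}

Keep the notation of \S\ref{sec:completed}, and put $\beta=\beta_N$. This section proves:

\begin{theorem}\label{thm:key}
There is a constant $C$ such that the following holds for all small $\rho$ and every ideal $I\subset\T[1/p]$ of finite codimension $\ell\geqslant1$. There is a non-zero homogeneous $\Theta\in\widetilde S$ such that
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(i)] $\Theta$ is algebraic over $\F[\varpi^{\pm1}][P]$;
\item[(ii)] $\Theta$ has degree at most $C\ell^{1/\beta}$ in $x$;
\item[(iii)] for each basis vector $e$, the element $\Theta e$ is the $w_\rho$-symbol of an element of $I\cM$.
\end{enumerate}
The meaning of `small' does not depend on $I$.
\end{theorem}

\subsection{Slopes}

Let $\cK$ be the completion, for $\ord$, of the skew field of fractions of $\Omega$. An automorphism $a$ of a finite-dimensional $\cK$-space is \emph{pure of slope} $\sigma$ if $\ord(a^jy)-\ord(y)-j\sigma$ is bounded for $j\in\Z$ and $y\neq0$, in any basis. A nilpotent endomorphism is pure of slope $\infty$.

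\begin{lemma}\label{lem:slopes}
Let $a$ be an endomorphism of a $\cK$-space $W$ of dimension at most $h$. Then $W$ is a direct sum of subspaces on which $a$ is pure, of distinct slopes in $\frac1{h!}\Z\cup\{\infty\}$. They are stable under every endomorphism commuting with $a$.
\end{lemma}

\begin{proof}
By Fitting's lemma we may assume that $a$ is invertible. Suppose first that $W$ is simple over $\cK[a]$, of dimension $r$. Let $\mathfrak M$ be the maximal ideal of the valuation ring, let $\cL$ be a lattice, and let $c$ be the relative length of $a\cL$ in $\cL$. The operation $\gamma=\mathfrak M^{-c}a^r$ on lattices has relative length zero.

Put $\cL_\pm=\sum_{j\geqslant0}\gamma^{\pm j}\cL$. If both contained $\mathfrak M^{-1}\cL$, then for large $k$ the lattice $\cL'=\sum_{|j|\leqslant k}\gamma^j\cL$ would contain $\mathfrak M^{-1}\cL'$, which is absurd. So one of them, say $\cL_+$, is not $W$. The largest subspace in $\cL_+$ does not depend on $\cL$. It is therefore $a$-stable, hence zero. Since $\cK$ is complete, a submodule containing no line is finitely generated. Thus $\cL_+$ is a lattice with $\gamma\cL_+\subset\cL_+$, and equality holds by comparing lengths. So $a$ is pure of slope $c/r$.

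An extension of pure spaces of equal slope is pure, by the ultrametric inequality. If $A,A'$ are pure of different slopes, a geometric series inverts $Y\mapsto AY-YA'$. So there are neither maps nor extensions between different slopes.
\end{proof}

Decompose $\cK^h=\cK\otimes\overline\cM$ into indecomposable $\T$-stable subspaces. On each, every $T\in\T$ is pure, and its slope defines a valuation on $\T/\varpi$. This valuation is non-negative, and positive on $\fJ$. Collecting summands with the same valuation, we obtain
\[
\cK^h=W_1\oplus\dots\oplus W_r,\qquad\text{with distinct valuations }\nu_1,\dots,\nu_r.
\]

Fix $(W,\nu)=(W_i,\nu_i)$. Given finitely many $T_j\in\T$ and rationals $\kappa_j\leqslant\nu(T_j)$, the function
\[
\omega(y)=\min_{\gamma\geqslant0}\big(\ord(T^\gamma y)-\textstyle\sum\gamma_j\kappa_j\big)
\]
is a valuation on $W$ at bounded distance from $\ord$, and $T_j$ raises it by at least $\kappa_j$. We call $\omega$, or any translate of it, \emph{adapted} to the $(T_j,\kappa_j)$. Suppose $T\in\T$ raises $\omega$ by at least $\kappa$. The induced operator of degree $\kappa$ on $\gr_\omega W$ is nilpotent if $\nu(T)>\kappa$. It is bijective if $\nu(T)=\kappa$, as one sees by comparing lengths of lattices.

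\begin{lemma}\label{lem:trdeg}
The graded domain $\cB=\gr_\nu(\T/\varpi)$ has transcendence degree at least $\beta$ over $\F$.
\end{lemma}

\begin{proof}
Let $I_k=\{\nu\geqslant k\}$, so that $\dim\T/I_k=\dim\cB_{<k}$ is finite. Below we translate each adapted $\omega$ so that its minimum on the projections of the basis vectors to $W$ is zero. Let $y$ be a projection attaining the minimum.

First take $\omega$ adapted to generators of $I_k$, with all $\kappa_j=k$. The map $\overline\cM\to W/\{\omega\geqslant k\}$ kills $I_k\overline\cM+\fm^k\overline\cM$. The elements $b^\alpha y$ with $|\alpha|<k$ are independent in its image. Nakayama's lemma and Proposition \ref{prop:support} give $k^{N^2}\ll\dim(\T/I_k)\,k^{\beta_{N-1}}$, that is,
\[
\dim\cB_{<k}\gg k^\beta .
\]

Suppose that $\cB$ has transcendence degree $\delta<\beta$. Now take $\omega$ adapted to lifts $T_j$ of a homogeneous basis of $\cB_{<k}$, with $\kappa_j=\nu(T_j)$. Their symbols $\bar T_j$ act on the finite-dimensional space $\Frac(S)\otimes_S\gr_\omega W$. A polynomial in the $\bar T_j$ over $\F$ is nilpotent if it vanishes in $\cB$, and invertible otherwise. For homogeneous polynomials this was noted above, and the general case follows by considering the lowest component that survives in $\cB$.

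Take a field quotient of the cyclic $\Frac(S)[\bar T_j]$-module generated by the symbol of $y$. It contains $S$ and a copy of the subring of $\cB$ generated by $\cB_{<k}$. Some $N^2-\delta$ of the variables $x_a$ are algebraically independent over that subring. So the elements $b^\alpha T_jy$, with $\alpha$ supported on those variables and $|\alpha|<k$, have linearly independent symbols of degree less than $2k$. They therefore come from independent elements of $\overline\cM/\fm^{2k}\overline\cM$. Hence $k^{N^2-\delta}\dim\cB_{<k}\ll k^{N^2}$, contradicting the lower bound.
\end{proof}

For each $i$, choose $T_{i,1},\dots,T_{i,\beta}\in\T$ with algebraically independent symbols for $\nu_i$. Taking powers, we may assume that the $\nu_i(T_{i,j})$ are integers.

We also choose $a\in\T$ whose slopes $\sigma_i=\nu_i(a)$ are distinct integers, and number them so that $\sigma_1<\dots<\sigma_r$. To find $a$, note that no prime $\{\nu_i=\infty\}$ contains $\fJ$, by Lemma \ref{lem:trdeg}. So some element of $\fJ$ has all its slopes finite. Adding a high power of it to an element separating $\nu_i$ from $\nu_j$ gives a separating element with finite slopes. A product of suitable powers of these elements will do.

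Using an adapted valuation, choose a basis of $W_i$ in which $a$ and the $T_{i,j}$ have order equal to their slopes. Their symbols $\bar a_i,\bar T_{i,j}$ are commuting matrices of homogeneous fractions over $S$. The matrix $\bar a_i$ is invertible. So is every non-zero polynomial in the $\bar T_{i,j}$ over $\F$, and hence over $\F(\varpi)$.

\subsection{Lifting to characteristic zero}

Let $\cK_\rho\supset\cD_\rho$ be the completion, for $w_\rho$, of the skew field of fractions of $\Lambda$. An operator has \emph{order at least} $\kappa$ if it raises the valuation in use by at least $\kappa$.

\begin{lemma}\label{lem:lift}
There is $C_0$ such that for all small $\rho$ there is a $\T$-stable decomposition $\cK_\rho^h=\bigoplus W_{i,\rho}$, with bases of the summands, satisfying:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(i)] the valuation $\omega$ defined by these bases satisfies $|\omega-w_\rho|\leqslant C_0\rho$;
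\item[(ii)] on $W_{i,\rho}$, the operators $a$ and $T_{i,j}$ have orders $\rho\sigma_i$ and $\rho\nu_i(T_{i,j})$, and symbols $\bar a_i$ and $\bar T_{i,j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a large integer $k$. Approximate the union of our bases by a basis of $(\Frac\Omega)^h$, so closely that the matrices of $a$ and of all the $T_{i,j}$ change only in order at least $k$.

The set $\Lambda\smallsetminus\varpi\Lambda$ is an Ore set, since $\Lambda$ and $\Omega$ are Noetherian domains and $\varpi$ is central. The localisation is a local ring with residue skew field $\Frac\Omega$, and we lift the new basis to it. If an element $y$ of this ring has reduction $\bar y\neq0$, then for small $\rho$ we have $w_\rho(y)=\rho\ord(\bar y)$, and $y,\bar y$ have the same symbol. If $\bar y=0$, then $w_\rho(y)/\rho\to\infty$. So for small $\rho$ our finitely many matrices have off-diagonal blocks of valuation at least $k\rho$, and the diagonal blocks named in (ii) have the required symbols. The change of basis and its inverse have valuation at least $-C_0\rho$.

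Let $A_i$ be the diagonal blocks of $a$. For $i\neq j$, the map $Y\mapsto A_iY-YA_j$ is bijective and shifts valuations by $\rho\min(\sigma_i,\sigma_j)$. By successive approximation, conjugation by some $1+Y$ with $w_\rho(Y)\geqslant(k-\sigma_r)\rho$ makes $a$ block diagonal. Everything commuting with $a$ is then block diagonal too. If $k$ was chosen large enough, the symbols are unchanged.
\end{proof}

\begin{lemma}\label{lem:algebraic}
All eigenvalues of $\bar a_i$ and $\bar T_{i,j}$ are algebraic over $\F(P)$.
\end{lemma}

\begin{proof}
Fix one small $\rho$, an index $i$, and a system $\chi$ of joint eigenvalues of $\bar a_i$ and the $\bar T_{i,j}$. Let $u$ be $a$ or some $z_d$, and let $\chi(u)$ mean $\chi(\bar a_i)$ or $\bar z_d$ respectively. We claim that $\chi(u),\chi(\bar T_{i,1}),\dots,\chi(\bar T_{i,\beta})$ are algebraically dependent over $\F(\varpi)$.

Suppose not. Let $f$ be any non-zero polynomial over $L$ in $\beta+1$ variables, of degree at most $D$, scaled to be primitive over $\cO$. Then the initial form of $f$ gives a non-zero symbol for $f(u,T_{i,1},\dots,T_{i,\beta})$ on $W_{i,\rho}$. So some entry $\lambda$ of the standard matrix of this operator has $w_\rho(\lambda)\leqslant C_1D$. We also have $w_{\rho/2}(\lambda)\geqslant-C_1D$. Any monomial $x^\alpha$ in the $w_\rho$-symbol of $\lambda$ satisfies $\rho|\alpha|/2\leqslant w_\rho(\lambda)-w_{\rho/2}(\lambda)$, so $|\alpha|=O(D)$. By Lemma \ref{lem:poly}, the operator is non-zero on $\cC_{\leqslant C_2D}$. Here $C_1,C_2$ do not depend on $f$ or $D$. By \eqref{eq:count} we get $D^{\beta+1}\ll D^\beta$, which is absurd.

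Let $\mathcal E$ be the algebraic closure of $\F(\chi(\bar T_{i,1}),\dots,\chi(\bar T_{i,\beta}))$ in $\overline{\Frac S}$. It has transcendence degree $\beta$. The field $\mathcal E(\varpi)$ is algebraically closed in $\overline{\Frac S}(\varpi)$, so by the claim it contains $\chi(\bar a_i)$ and all the $\bar z_d$. By \eqref{eq:casimir}, all $P_{d,j}$ lie in $\mathcal E$. By Proposition \ref{prop:Z}(i), $\mathcal E$ is then algebraic over $\F(P)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}

The ring $\Lambda[1/p]\otimes\T$ acts on each $W_{i,\rho}$, and we measure orders with $\omega$. Constants below depend on neither $\rho$ nor $I$. As $1/\rho\in\Z$, all orders lie in $\rho\,v_p(\varpi)\Z$. So a strict inequality between orders always has a gap of at least $\rho\,v_p(\varpi)$.

By Lemma \ref{lem:algebraic} there is a non-zero homogeneous $s\in\F[P]$ such that the eigenvalues of all $s\bar a_i$ and $s\bar T_{i,j}$ are integral over $\F[P]$. Let $\tilde s\in\Lambda$ have symbol $s$.

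\emph{Step 1: separating the summands.} The coefficients of $\det(sY-s\bar a_j)$, as a polynomial in $Y$, are homogeneous and integral over $\F[P]$. In particular they lie in $S$. Lift them to $\Lambda$ and substitute $Y=a$, obtaining $R_j\in\Lambda[a]$. Its constant term has non-zero symbol, of degree $\kappa_j'$ say. The operator $R_j$ on $W_{l,\rho}$ behaves as follows:
\begin{itemize}\setlength{\itemsep}{0pt}
\item for $l>j$, it has order $\kappa'_j$ and the symbol of its constant term;
\item for $l=j$, it has order greater than $\kappa'_j$, by Cayley--Hamilton;
\item for $l<j$, it has order at least $\kappa'_j-O(\rho)$.
\end{itemize}
Choose constants $n_{r-1},\dots,n_1$ in turn, each large in terms of the earlier ones, and put
\[
Q_i=a\prod_{j<i}R_j^{n_j}.
\]
Then the order of $Q_i$ on each $W_{l,\rho}$ with $l\neq i$ exceeds its order on $W_{i,\rho}$ by at least $\rho$. Its symbol on $W_{i,\rho}$ is $\bar a_i$ times a non-zero scalar integral over $\F[P]$.

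\emph{Step 2: elements of $I$.} Let $D$ be least with $\binom{D+\beta}\beta>\ell$, so that $1\leqslant D\ll\ell^{1/\beta}$. For each $i$ there is a primitive polynomial $f_i$ over $\cO$, of degree at most $D$, with
\[
T_i=f_i(T_{i,1},\dots,T_{i,\beta})\in I .
\]
On $W_{i,\rho}$ the symbol of $T_i$ is the initial form of $f_i$ evaluated at the $\bar T_{i,j}$. This is invertible, and the order is $O(D\rho)$. On every summand $T_i$ has order at least $-2C_0\rho$, because it preserves $\cM$. So for a suitable $k=O(D)$, the element
\[
B_i=\tilde s^{\,k+D}Q_i^kT_i\ \in\ \Lambda[1/p]\otimes I
\]
has some order $\kappa_i$ on $W_{i,\rho}$ and larger order on the other summands. Its symbol on $W_{i,\rho}$ is invertible, with eigenvalues integral over $\F[\varpi^{\pm1}][P]$. The entries of this symbol are $\F[\varpi^{\pm1}]$-combinations of homogeneous fractions of degree $O(D)$ in $x$.

\emph{Step 3: Cayley--Hamilton.} The coefficients of the characteristic polynomial of that symbol are thus homogeneous elements of $\widetilde S$, integral over $\F[\varpi^{\pm1}][P]$, of degree $O(D)$ in $x$. Lift them to $\gamma_{i,l}\in\Lambda[1/p]$, and put $A_i=\sum_l\gamma_{i,l}B_i^l$. We have $\gamma_{i,0}\neq0$. The order of $A_i$ is at least $w_\rho(\gamma_{i,0})$ on every summand, and is strictly larger on $W_{i,\rho}$. Fix an integer $n_0>2C_0/v_p(\varpi)$, and put
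\[
A=(A_1\cdots A_r)^{n_0},\qquad\gamma=(\gamma_{1,0}\cdots\gamma_{r,0})^{n_0}.
\]
Then $A$ has order greater than $w_\rho(\gamma)+2C_0\rho$. By Lemma \ref{lem:lift}(i), $w_\rho(Ae)>w_\rho(\gamma)$ for each basis vector $e$. Also $\gamma-A$ lies in the two-sided ideal $\Lambda[1/p]\otimes I$. So $(\gamma-A)e\in I\cM$ has symbol $\Theta e$, where $\Theta$ is the symbol of $\gamma$. This $\Theta$ satisfies (i)--(iii). \qed

\section{Non-vanishing of periods}\label{sec:proof}

We now construct the spaces $\cW_m$ and prove Theorems \ref{thm:A} and \ref{thm:B}.

\subsection{Local preliminaries}

For $\xi\in M_N(\F_p)$ and $m\geqslant2$, define a character of $K_N(m-1)/K_N(m)$ by
\[
\psi_\xi(1+p^{m-1}Y)=\zeta_p^{\sum_a\xi_aY_a}.
\]
It is normalised by $K_N(1)$. For $N=n+1$ it restricts to $\psi_{\xi^\flat}$.

\begin{lemma}\label{lem:local}
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(i)] If $\xi$ has a cyclic vector, a non-zero representation of $K_N(1)$ on which $K_N(m-1)$ acts by $\psi_\xi$ has dimension at least $p^{(m-3)\beta_{N-1}}$.
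\item[(ii)] If $\xi$ is regular nilpotent, an irreducible generic representation of $\GL_N(\Q_p)$ contains $\psi_\xi$ for all large $m$.
\item[(iii)] If $\xi$ has irreducible characteristic polynomial, an irreducible representation of $\GL_N(\Q_p)$ containing $\psi_\xi$ is supercuspidal.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The characters of the abelian group $K_N(\lceil m/2\rceil)/K_N(m)$ that occur correspond to lifts of $\xi$ modulo $p^{\lfloor m/2\rfloor}$. The centraliser of such a lift is free of rank $N$. So its $K_N(1)$-orbit has $p^{(\lfloor m/2\rfloor-1)(N^2-N)}$ elements.

(ii) Let $\psi$ be an additive character of conductor $\Z_p$. By Rodier \cite{Rod}, for large $l$ the representation contains the character $1+Y\mapsto\psi(p^{-2l}\sum Y_{i,i+1})$ of $K_N(l)$. Conjugating by $\mathrm{diag}(1,p,\dots,p^{N-1})^{\pm1}$ replaces $2l$ by $2l+1$ on $K_N(l+N)$. Restrict to $K_N(m-1)$, and use that all regular nilpotent matrices over $\F_p$ are conjugate.

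(iii) If $\psi_\xi$ occurs in a proper parabolic induction, the Iwasawa decomposition shows that a $\GL_N(\Z_p)$-conjugate of it is trivial on the unipotent radical. Then $\xi$ preserves a proper non-zero subspace of $\F_p^N$.
\end{proof}

\subsection{The test spaces}

Fix $\xi$ as in Proposition \ref{prop:dominant}, and put $K=K_{n+1}(1)$. Subscripts $G$ and $H$ indicate the group to which an object of \S\ref{sec:completed} is attached. Enlarge $L$ so that the fixed representation is defined over $L$, as a subspace $\pi_f\subset\cA_H$ or $\Pi_f\subset\cA_G$. Let $\mathfrak p$ be the kernel of its eigencharacter on $\T_H$ or $\T_G$. It suffices to prove each theorem for one $U$, as it then follows for all smaller ones.

\emph{Case A.} Choose $U$ so small that $\pi$ has $U_H$-fixed vectors, where $U_H=U\cap H(\A_f^v)$, and that $\langle g\mathsf e,\mathsf e\rangle\in1+3\widehat\cO_E$ for all $g\in UK$. Suppose that $\gamma\in G(F)$ lies in $H(\A_f)UKH(\A_f)$. Then $\langle\gamma\mathsf e,\mathsf e\rangle$ lies in $1+3\cO_E$ and has all its absolute values at most $1$. So it equals $1$, and $\gamma\in H(F)$. It follows that
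\[
\big(H(F)\backslash H(\A_f)\big)\times^{U_HK_n(1)}UK\ \longrightarrow\ G(F)\backslash G(\A_f)
\]
is injective, with open and closed image. Thus, for suitable bases, $\cM_G=(\Lambda_G\otimes_{\Lambda_H}\cM_H)\oplus\cM'$, where $\cM'$ corresponds to the complement of the image.

Let $\cF_m$ consist of those $f\in\cA_G^U$ that are supported on the image, transform by $\psi_\xi$, and satisfy $(gf)|_{H(\A_f)}\in\pi_f$ for all $g\in K$. This is the representation of $K$ induced from the $\psi_{\xi^\flat}$-eigenspace of $\pi_f^{U_H}$, viewed as a representation of $K_n(1)K_{n+1}(m-1)$. By Lemma \ref{lem:local}, for large $m$,
\[
\dim\cF_m\gg p^{m(2n+1)}p^{m\beta_{n-1}}=p^{m\beta}.
\]
Let $I\subset\T_G[1/p]$ be the annihilator of $\cF_m$.

\emph{Case B.} Choose a level $U_0\subset G(\A_f^v)$ with $\Pi_f^{U_0}\neq0$, and use it to define $\cM_G$. By weak approximation we may take the representatives $\gamma_j$ trivial at all places above $p$. Let $U=H(\A_f^v)\cap\bigcap_j\gamma_jU_0\gamma_j^{-1}$. The restriction maps $r_j(\phi)=\phi(\,\cdot\,\gamma_j)|_{H(\A_f)}$ dualise to $\Lambda_H$-linear maps $\iota_j:\cM_H\to\cM_G$. These do not decrease $w_\rho$. Every basis vector of $\cM_G$ is the image of a basis vector under some $\iota_j$.

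Let $\cF_m$ be the $\psi_\xi$-eigenspace of $\Pi_f^{U_0}$. By Lemma \ref{lem:local}, again $\dim\cF_m\gg p^{m\beta}$ for large $m$. Let $I\subset\T_H[1/p]$ be the annihilator of $\sum_jr_j(\cF_m)$.

\medskip

In both cases put $\cW_m=\cF_m\otimes V_v\subset\cC_G$, and let $\ell$ be the codimension of $I$. As the Hecke action on classical forms is semisimple, $\ell\geqslant1$ is the number of eigensystems that occur in $\cF_m$ in Case A, and in $\sum r_j(\cF_m)$ in Case B.

For each of these eigensystems, choose an automorphic representation onto which that space has non-zero orthogonal projection. It forms a distinguished pair with the fixed representation. This is immediate in Case B. In Case A it holds because the inner product of $f\in\cF_m$ with a $U$-invariant form is an average over $K$ of periods against elements of $\pi$. The chosen representation has $U$-fixed vectors transforming by $\psi_\xi$ in Case A and by $\psi_{\xi^\flat}$ in Case B. By Lemma \ref{lem:local} it is supercuspidal at $v$, and it has $\gg p^{m\beta_{N-1}}$ vectors of level $UK_N(m)$, where $N$ is its rank. Since $\beta+\beta_{N-1}=N^2$, both theorems follow from the next result.

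\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}}

\begin{proposition}
We have $\ell\gg p^{m\beta}$ as $m\to\infty$.
\end{proposition}

\begin{proof}
Take $\rho=\rho_{m-2}$, and let $S$ be the graded ring for $G$. Let $\cI\subset\cM_G[1/p]$ be the annihilator of $\cW_m$, a $\Lambda_G$-submodule with quotient $\cW_m^*$. We exhibit three kinds of elements of $\widetilde S$ that kill $\widetilde S^h/\gr\cI$.

\emph{The fixed form.} Since $\mathfrak p+(\varpi)\supset\fJ$, Proposition \ref{prop:support} gives finitely many elements of $\mathfrak p\cM$, on the group of the fixed form, whose symbols for small $\rho$ are the $P_{d,j}^qe$. They lie in $\cI$, and in Case A so does $\cM'$. Hence $\widetilde S^h/\gr\cI$ is killed by a homogeneous ideal $J\subset S$, independent of $m$, whose zero set is $Y$.

\emph{The varying forms.} Apply Theorem \ref{thm:key} to $I$. In Case A we have $I\cM_G\subset\cI$, and in Case B we have $\iota_j(I\cM_H)\subset\cI$ for all $j$. In both cases, the resulting $\Theta$ kills $\widetilde S^h/\gr\cI$.

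\emph{The level.} The element $g_a^{p^{m-2}}$ acts on $\cF_m^*$ by $\zeta_p^{-\xi_a}$. So $\cW_m^*$ is killed by
\[
\prod_u\Big((1+b_a)^{p^{m-2}}-\zeta_p^{-\xi_a}u^{p^{m-2}}\Big),
\]
where $u\in1+p\Z_p$ runs over the eigenvalues of $g_a$ on $V_v^*$, with multiplicity. Each factor has symbol $x_a^{p^{m-2}}-\xi_a\eta$, where $\eta$ is the symbol of $\zeta_p^{-1}-1$.

The last relation also shows that the eigenvalues of $b_a$ on $\cW_m^*$ have valuation at least $\rho$. So $\cM_G[1/p]\to\cW_m^*$ is continuous for $w_\rho$, and the quotient filtration is separated. Therefore $\dim\cW_m$ is the rank of $\widetilde S^h/\gr\cI$ over $\F[\varpi^{\pm1}]$, which we compute by setting $\varpi=1$. Let $\Theta_1\in S$ be the specialisation of $\Theta$. The third set of relations becomes $(x_a-c'\xi_a)^{p^{m-2}\dim V_v}$, for some $c'\in\F^\times$. Writing $\mathfrak n$ for the maximal ideal of $c'\xi$, we find
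\[
\dim\cW_m\leqslant h\dim S/(J,\Theta_1,\mathfrak n^k),\qquad k=(n+1)^2p^{m-2}\dim V_v .
\]

Extend scalars to $\overline\F_p$, and fix a filtration of $S/J$ whose quotients are of the form $S/\mathfrak q$, with $\mathfrak q\supset J$ a homogeneous prime. It is enough to bound each $\dim S/(\mathfrak q,\Theta_1,\mathfrak n^k)$. This is zero if $\xi\notin V(\mathfrak q)$, and it is $O(k^{\beta-1})$ if $\dim V(\mathfrak q)<\beta$.

Otherwise $V(\mathfrak q)$ is a component of $Y$ through $\xi$, so $\Phi$ is dominant on it by Proposition \ref{prop:dominant}. By Theorem \ref{thm:key}(i), $\Theta$ divides a non-zero element of $\F[\varpi^{\pm1}][\Phi]$. So $\Theta$ does not vanish identically on $\mathbf G_m\times V(\mathfrak q)$. As $\Theta$ is homogeneous and $V(\mathfrak q)$ is a cone, it follows that $\Theta_1\notin\mathfrak q$. Polynomials of degree at most $k$ surject onto $S/\mathfrak n^k$. Hence
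\[
\dim S/(\mathfrak q,\Theta_1,\mathfrak n^k)\leqslant\dim(S/\mathfrak q)_{\leqslant k}-\dim(S/\mathfrak q)_{\leqslant k-\deg\Theta_1}\ll\ell^{1/\beta}k^{\beta-1},
\]
by Theorem \ref{thm:key}(ii). Altogether $p^{m\beta}\ll\dim\cW_m\ll\ell^{1/\beta}p^{m(\beta-1)}$, and so $\ell\gg p^{m\beta}$.
\end{proof}

\section*{Glossary of key notation}
{\footnotesize\noindent
$\beta_N$, $K_N(m)$ \dotfill $N(N+1)/2$; principal congruence subgroup (\S1.1)\\
$P$, $Z_N$ \dotfill twisted Hitchin map and its zero fibre (\S2.1)\\
$X^\flat$, $Y$, $\Phi$, $\xi$ \dotfill upper left block; data of Cases A and B (\S2.2)\\
$\Lambda$, $\Omega$, $S$, $\widetilde S$, $w_\rho$ \dotfill Iwasawa algebras, graded rings and valuations (\S3.1)\\
$\cA$, $\cC$, $\cM$, $\T$ \dotfill classical and $p$-adic forms, completed homology, Hecke algebra (\S3.2)\\
$W_i$, $\nu_i$ \dotfill slope summands and their valuations (\S4.1)\\
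$\psi_\xi$, $\cF_m$, $\cW_m$ \dotfill characters and test spaces (\S5)\par}

\end{document}
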